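\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Polyharmonic Expansions in Arbitrary Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The number of paths of length $n$ between two points of a cone is expected to have a complete asymptotic expansion in powers of $n$, with discrete polyharmonic functions as coefficients. In this article it is shown that one half of this expectation is always true, while the other half is almost always false. In every Lipschitz cone of any dimension, the dependence on the endpoints is described to all orders by the discrete polyharmonic functions of polynomial growth, multiplied by finite differences of scalar sequences with explicit leading behaviour. This holds for centred lattice walks with finitely many steps, for walks with internal states, and for the walk on a supercritical percolation cluster; in particular, the theorem of Denisov and Wachtel extends to the latter two. On the other hand, among planar wedges or circular cones, the openings for which there is a complete expansion in powers of $n$ and $\log n$ form a set of Hausdorff dimension zero.
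\end{abstract}

\section{Introduction and Motivation}

Fix a cone $K\subset\R^d$ and a finite set of weighted steps, and let $q(x,y;n)$ be the total weight of the paths of length $n$ which lead from $x$ to $y$ without leaving $K$. For the four nearest neighbour steps with weight $\frac14$ in the quarter plane $\{i,j\geq1\}$ there is a product formula. For $n$ of the right parity it gives
\begin{equation}\label{eq:sw}
q\big((1,1),(i,j);n\big)=\frac{32}{\pi n^3}\left(ij-\frac{ij(2i^2+2j^2+11)}{2n}+O(n^{-2})\right).
\end{equation}
The first coefficient is annihilated by the discrete Laplacian $\triangle$ of the walk, and the second one by $\triangle^2$.

The first term is understood in great generality. For centred walks in a large class of cones, Denisov and Wachtel \cite{DW} proved that
\begin{equation}\label{eq:dw}
q(x,y;n)\sim c\,V(x)V^*(y)\,n^{-p-d/2},
\end{equation}
where $V,V^*$ are discrete harmonic functions and $p$ is the degree of the positive harmonic function of the limiting Brownian motion. Estimates of the right order go back to Varopoulos \cite{Var}. Chapon, Fusy and Raschel \cite{CFR} observed that the Brownian heat kernel of a cone has a complete expansion with polyharmonic coefficients, and proposed a discrete counterpart of the form
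\begin{equation}\label{eq:cfr}
q(x,y;n)\sim\sum_{r\geq1}v_r(x,y)\,n^{-\alpha_r},\qquad v_r\text{ discrete polyharmonic}.
\end{equation}
Nessmann \cite{N1} constructed all polyharmonic functions for small steps in the quarter plane. He asked whether expansions with polyharmonic coefficients exist in general, which polyharmonic functions occur in them, and what can be said for large steps and in higher dimension. Complete expansions have since been found in dimension one \cite{DTW,Tar}, for orbit-summable models \cite{N2}, and for two decoupled models \cite{EPNR}, one of which shows that powers of $\log n$ have to be allowed in \eqref{eq:cfr}. All these results start from exact formulas. No such formula is available for a wedge with irrational slope or for a circular cone, let alone for a walk in an inhomogeneous medium.

The goal of this article is to settle what remains of \eqref{eq:cfr} in a general cone. Formula \eqref{eq:cfr} makes one claim about $x,y$ and another one about $n$, and the two have opposite fates.

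The claim about $x$ and $y$ always holds. Let $p=p_1<p_2\leq\dots$ be the degrees of the homogeneous harmonic functions of $K$, and write $\nabla f(n)=f(n+1)-f(n)$. We will show that, to all orders,
\begin{equation}\label{eq:intro}
q(x,y;n)\sim\sum_{i,j\geq1}\ \sum_{k,l\geq0}v_{i,k}(x)\,v^*_{j,l}(y)\,\nabla^{k+l}f_{ij}(n).
\end{equation}
Here $\triangle v_{i,0}=0$ and $\triangle v_{i,k+1}=v_{i,k}$, the $v^*_{j,l}$ satisfy the transposed equations, and the sequences $f_{ij}$ do not depend on $x,y$. One has $f_{jj}(n)\sim c_jn^{-p_j-d/2}$ with explicit $c_j$. The proof needs little more than a local limit theorem for the unconstrained walk. It therefore applies to rough cones, to paths controlled by a finite automaton, and to percolation clusters. To the best of my knowledge, even \eqref{eq:dw} is new in the last two cases; see \cite{DZ} for exit times of Markov chains under different assumptions.

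The claim about $n$ almost always fails. For any fixed walk, the wedges or circular cones in which $q(x,y;n)$ has a complete expansion in powers of $n$ and $\log n$ form a set of Hausdorff dimension zero, even if complex exponents are allowed. For almost every planar wedge there is no such expansion with relative error $O(n^{-1-\varepsilon})$. The reason is that paths of length $n$ see too few lattice points to know the exponent $p$ that precisely.

Some of the tools are borrowed from elsewhere. We pass to self-similar variables, as is customary for parabolic equations \cite{GW}, and use a Levinson-type argument for perturbed recurrences \cite{BL}. The outcome is a parabolic relative of large-scale regularity and multipole expansions in homogenization \cite{AD,BGO}. The negative result is reminiscent of the failure of Edgeworth expansions for atomic distributions \cite{DF}, although the proof is different.

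The article is organized as follows:
\begin{itemize}
\item In Section~\ref{sec:prelim}, the cones and walks are defined, and the continuous theory is recalled.
\item In Section~\ref{sec:bm}, the killed walk is compared with killed Brownian motion.
\item In Section~\ref{sec:exp}, the expansion \eqref{eq:intro} is proven (Thm.~\ref{thm:main}) and the polyharmonic functions occurring in it are identified (Cor.~\ref{cor:basis}).
\item In Section~\ref{sec:powers}, it is shown that expansions in powers are exceptional (Thm.~\ref{thm:fail}).
\item Section~\ref{sec:outlook} lists some open questions.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

Let $d\geq2$ and $\br{x}=1+|x|$, and let $G_t$ be the centred Gaussian density on $\R^d$ with covariance $t\cdot\mathrm{Id}$. Constants $c,C$ may change from line to line. A quantity is called \emph{negligible} if it is $O(n^{-A})$ for every $A$.

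\subsection{Cones and walks}

An open connected cone $K\neq\R^d$ with vertex $0$ is \textbf{admissible} if there is $c>0$ such that every ball $B(z,r)$ with $z\notin K$ contains a ball of radius $cr$ disjoint from $K$. Convex cones are admissible, and so are cones whose section with the unit sphere is a Lipschitz domain. All our cones are admissible. We put $\delta(x)=\operatorname{dist}(x,\R^d\setminus K)$.

A \textbf{walk} is a Markov chain $(X_n)$ with transition matrix $P$ on a countable set $\X$. Each state has a position in $\R^d$, denoted by the same letter. We assume that steps are bounded, that unit balls contain a bounded number of states, and that there is an invariant measure $\pi$ bounded away from $0$ and $\infty$. Writing $g_n(x,y)=P^n(x,y)/\pi(y)$, we also assume that for some $\eta>0$:
\begin{enumerate}[label=(\roman*)]
\item $g_n(x,y)\leq Ce^{-|x-y|^2/Cn}$ for all $x,y$ and $n\geq1$.
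\item $|g_n(x,y)-G_n(x-y)|\leq Cn^{-d/2-\eta}$ for $n$ large and $|x|,|y|\leq n^5$.
\item For $r$ large, each cube of side $r$ inside $B(0,r^5)$ has $\pi$-mass $r^d(1+O(r^{-\eta}))$.
\end{enumerate}
These properties are inherited by the time-reversed walk. A weighted geometric mean of the bounds (i) and (ii) for $|g_n-G_n|$ shows that $g_n(x,y)\leq Cn^{-d/2}e^{-|x-y|^2/Cn}$ in the range of (ii).

After a linear change of coordinates and a normalization of $\pi$, the following are walks.
\begin{enumerate}[label=(\alph*)]
\item \emph{Lattice walks}, that is, irreducible aperiodic random walks on $\Z^d$ with finitely many steps and zero drift. Here (i) is Hoeffding's inequality, and (ii) holds for all $x,y,n$ with $\eta=\frac12$ \cite[Sec.~2.3]{LL}.

\item \emph{Walks with internal states}, that is, irreducible aperiodic translation invariant chains on $\Z^d\times F$, with $F$ finite, finitely many steps and zero drift. The position is a martingale up to a bounded function of the internal state, which gives (i). Property (ii) is the classical local limit theorem, obtained by Fourier inversion around the Perron eigenvalue \cite{KS}.

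\item \emph{The walk on the infinite cluster of supercritical bond percolation on $\Z^d$}, which crosses each adjacent open edge with probability $1/4d$ and otherwise stays put. Almost surely it satisfies (i)--(iii) with constant $\pi$, for the following reasons.

Property (i) is the Carne--Varopoulos bound \cite{Ca}. Dario and Gu \cite[Thm.~1]{DG} proved that the continuous-time kernel $e^{t(P-I)}(x,y)$ differs from a constant multiple of a Gaussian density by at most $Ct^{-d/2-1/4}$ once $t\geq C\max(\mathcal T(y),|x-y|)$, where the variables $\mathcal T(y)$ have uniform stretched exponential tails. By Borel--Cantelli, this applies for $t=n$ large, $|y|\leq n^5$ and $|x-y|\leq n^{2/3}$. Now $P$ is symmetric with spectrum in $[0,1]$, where $|z^n-e^{n(z-1)}|\leq Cn^{-1}e^{n(z-1)/2}$. By the spectral theorem and Cauchy--Schwarz, $P^n(x,y)-e^{n(P-I)}(x,y)=O(n^{-d/2-1})$ in this range. For $|x-y|>n^{2/3}$, both terms in (ii) are negligible.

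Finally, the radius of a finite cluster has exponential tails \cite[Sec.~8.4]{Gr}. So up to negligible probability, membership in the infinite cluster is decided by the edges within distance $r^{1/4}$. Hoeffding's inequality and Borel--Cantelli then give (iii).
\end{enumerate}

We allow any way of \textbf{killing} the walk which agrees with $K$ up to a bounded distance. That is, we fix $b>0$ and a matrix $0\leq q(x,y;1)\leq P(x,y)$ which equals $P(x,y)$ if $\delta(x)>b$ and vanishes if $\operatorname{dist}(x,K)>b$. Its $n$-th power is $q(x,y;n)$. The \emph{standard killing} is $q(x,y;1)=P(x,y)\mathbf 1_{x,y\in K}$. The added freedom lets us treat a periodic walk by grouping its steps (see Section~\ref{sec:tableaux}). As usual, a step set with drift which is not contained in a half-space is reduced to zero drift by an exponential change of weights. The discrete Laplacian and its transpose are
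\[
\triangle v(x)=\sum_yq(x,y;1)v(y)-v(x),\qquad\triangle^*v(y)=\sum_xv(x)q(x,y;1)-v(y).
\]
A function on $\X$ is \textbf{polyharmonic} if it is annihilated by a power of $\triangle$. The Dirichlet condition is built into this definition.

It will be convenient to let the killed walk act on functions on $\R^d$. For $j$ large, tile the shell $4^j\leq|z|_\infty<4^{j+1}$ by cubes of side $2^j$, and take the remaining central cube as one more tile. Cut each tile into cells $C_x$, one for each state $x$ in it, with volumes $\mu(x)$ proportional to $\pi(x)$. By (iii), $\mu$ is bounded away from $0$ and $\infty$, and
\begin{equation}\label{eq:cells}
C_x\subset B(x,C\br{x}^{1/2}),\qquad\mu(x)=\pi(x)\big(1+O(\br{x}^{-\eta/2})\big).
\end{equation}
For lattice walks we use the Voronoi cells instead, so that $\mu=\pi$. Put
\[
Q_n(\xi,\xi')=q(x,y;n)/\mu(y)\qquad\text{for }\xi\in C_x,\ \xi'\in C_y.
\]
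These are sub-Markov densities, and $Q_{n+m}=Q_nQ_m$ as integral operators.

\subsection{Continuous polyharmonic functions}

Let $H_t(\xi,\xi')$ be the density of Brownian motion killed on leaving $K$. Let $m_1>0,m_2,\dots$ be an orthonormal basis of Dirichlet eigenfunctions of $K\cap S^{d-1}$, with eigenvalues $p_j(p_j+d-2)$, where $0<p=p_1<p_2\leq\dots$ (see \cite{BS}). The functions $u_j(\xi)=|\xi|^{p_j}m_j(\xi/|\xi|)$ are harmonic. We extend $H_t$ and $u_j$ by zero outside $K$. Since $K$ is admissible, the boundary regularity theory shows that $H_1$ and the $m_j$ are H\"older continuous, with an exponent depending only on $K$.

For an index $a=(j,k)$ with $j\geq1$, $k\geq0$, define the \emph{exponent} $\lambda_a=p_j+2k$ and
\begin{gather*}
u_a(\xi)=\frac{|\xi|^{2k}u_j(\xi)}{2^kk!\,(p_j+d/2)_k},\qquad h_a(\xi,t)=\sum_{s=0}^k\frac{(-t)^s}{s!}u_{j,k-s}(\xi),\\
E_a(\xi,t)=\partial_t^k\Big[c_j\,t^{-p_j-d/2}u_j(\xi)e^{-|\xi|^2/2t}\Big],\qquad c_j=\frac{2^{1-p_j-d/2}}{\Gamma(p_j+d/2)},
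\end{gather*}
where $(z)_k$ is the rising factorial. Then $\frac12\Delta u_{j,k+1}=u_{j,k}$. The function $E_a$ solves the forward heat equation and $h_a$ the backward one, so that
\[
E_a(\cdot,s)H_t=E_a(\cdot,s+t),\qquad H_th_a(\cdot,s+t)=h_a(\cdot,s).
\]
Under $(\xi,t)\mapsto(R\xi,R^2t)$, they are multiplied by $R^{-d-\lambda_a}$ and $R^{\lambda_a}$ respectively. Moreover,
\begin{equation}\label{eq:orth}
\int E_a(\cdot,t)h_b(\cdot,t)=\delta_{ab},\qquad\int E_{i,0}(\cdot,t)E_{j,0}(\cdot,t')=\delta_{ij}c_j(t+t')^{-p_j-d/2}.
\end{equation}
The second identity, and the first one for $k=0$, are Gamma integrals. In general, the first integral does not depend on $t$, so by scaling and orthogonality of the $m_j$ it vanishes unless $a=b$. Its value for $a=b$ follows by induction on $k$, by differentiating $\int E_{j,k-1}h_{j,k}=0$ in $t$.

\section{Comparison with Brownian Motion}\label{sec:bm}

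We first show that a walk which starts near the boundary is unlikely to survive.

\begin{lemma}\label{lem:surv}
There is $\kappa>0$ with the following property. If $n$ is large, $n^{1/3}\leq L\leq\sqrt n$, $|z|\leq n$ and $\delta(z)\leq2L$, then the walk started at $z$ survives up to time $n/10$ with probability at most $C(L/\sqrt n)^\kappa$. The same holds for the reversed walk and for Brownian motion.
\end{lemma}

\begin{proof}
Choose $z_0\notin K$ with $|z-z_0|\leq2L$. For an integer $A\geq2$, let $t_j=A^{2j}\lceil L\rceil^2$ and $s_j=|X_{t_j}-z_0|/\sqrt{t_j}$. We only consider $t_j\leq n/10$, so (ii) and (iii) apply throughout.

Condition on the past up to time $t_j$. By the Gaussian bound, $s_{j+1}$ has mean at most $s_j/A+C_0$. Suppose that $s_j\leq A$. The ball $B(z_0,\sqrt{t_{j+1}})$ contains a ball of comparable radius outside $K$, so by (ii) and (iii) the walk is killed by time $t_{j+1}$ with probability at least $c$. Neither $C_0$ nor $c$ depends on $A$, and we fix $A\geq2(2+C_0)$.

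For $0<\alpha<1$, H\"older's inequality bounds the conditional mean of $(1+s_{j+1})^\alpha\mathbf 1_{\text{alive}}$ by
\[
(1-c)^{1-\alpha}(2+C_0)^\alpha\quad\text{if }s_j\leq A,\qquad\qquad 2^{-\alpha}(1+s_j)^\alpha\quad\text{if }s_j>A.
\]
For $\alpha$ small, the first number is less than $1$. Hence the mean of $(1+s_j)^\alpha\mathbf 1_{\text{alive}}$ decreases geometrically in $j$. It is bounded for $j=0$, and the claim follows. The other two cases are identical.
\end{proof}

\begin{lemma}\label{lem:llt}
There is $\gamma>0$ such that for all large $n$ and all $\xi,\xi'\in\R^d$,
\begin{equation}\label{eq:llt}
|Q_n(\xi,\xi')-H_n(\xi,\xi')|\leq Cn^{-(d+\gamma)/2}\exp\left(-\frac{10|\xi-\xi'|}{\sqrt n}+\frac{|\xi|+|\xi'|}{20\sqrt n}\right).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to find $\varepsilon>0$ such that
\begin{equation}\label{eq:sup}
|Q_n(\xi,\xi')-H_n(\xi,\xi')|\leq Cn^{-d/2-\varepsilon}\qquad\text{for }|\xi|,|\xi'|\leq\sqrt n\log^2n.
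\end{equation}
Indeed, by (i) and \eqref{eq:cells}, for every $A$ both kernels are at most
\[
C_A\exp\big(-A|\xi-\xi'|/\sqrt n+(|\xi|+|\xi'|)/40\sqrt n\big).
\]
Outside the range of \eqref{eq:sup}, this already implies \eqref{eq:llt}. Inside it, a weighted geometric mean of the two bounds gives \eqref{eq:llt} for any $\gamma<2\varepsilon$.

Let $\varepsilon_0=\min(\eta/8,1/20)$, $M=\lfloor n^{\varepsilon_0/4}\rfloor$, $\ell=n/M$ and $L=\sqrt\ell\log n$. Choose times $0=n_0<\dots<n_M=n$ with gaps $\ell_j=n_j-n_{j-1}=\ell+O(1)$. Let $D$ be the union of the cells $C_x$ with $\delta(x)\geq L$ and $|x|\leq n^{2/3}$, and put
\[
A_j=\mathbf 1_DQ_{\ell_j}\mathbf 1_D,\qquad B_j=\mathbf 1_DH_{\ell_j}\mathbf 1_D.
\]

The difference $Q_n-A_1\cdots A_M$ comes from paths which are outside $D$ at some time $n_j$. Paths leaving $B(0,n^{2/3}/2)$ contribute a negligible amount. All others are within distance $2L$ of $\R^d\setminus K$ at such a time. If this happens for some $n_j\leq n/2$, apply the Markov property at the first one. By Lemma~\ref{lem:surv} and the bound $g_m\leq Cm^{-d/2}$, the contribution is at most $C(L/\sqrt n)^\kappa n^{-d/2}$. Times $n_j>n/2$ are treated by reversing the path. The same bound holds for $H_n-B_1\cdots B_M$. Note that $L/\sqrt n=M^{-1/2}\log n$.

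It remains to compare the two products. Starting in $D$, either process has negligible probability of moving by $L/3$ in time $\ell_j$. So on $D\times D$ we may replace the killed kernels by the free ones, up to a negligible error. By (ii) and \eqref{eq:cells},
\[
|A_j-B_j|\leq C\ell^{-d/2}\big(\ell^{-\eta}+L^{-\eta/2}+n^{1/3}\ell^{-1/2}\big)\leq C\ell^{-d/2}n^{-\varepsilon_0}.
\]
Both kernels are negligible for $|\xi-\xi'|>L$. Hence the integral of $|A_j-B_j|$ in either variable is at most $n^{-\varepsilon_0/2}$. Now write
\[
A_1\cdots A_M-B_1\cdots B_M=\sum_{j=1}^M(A_1\cdots A_{j-1})(A_j-B_j)(B_{j+1}\cdots B_M).
\]
In each term, one of the outer factors covers a time of at least $n/3$ and is bounded by $Cn^{-d/2}$. The other one has integral at most $1$ in its inner variable. The sum is therefore at most $CMn^{-\varepsilon_0/2}n^{-d/2}$, which proves \eqref{eq:sup}.
\end{proof}

In the classical setting, the exponent can be made explicit.

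\begin{lemma}\label{lem:convex}
For a lattice walk in a convex cone, \eqref{eq:llt} holds for every $\gamma<1$.
\end{lemma}

\begin{proof}
Write $A\lesssim B$ if $A\leq C(\log n)^CB$ up to a negligible term. We show that $|Q_n(x,y)-H_n(x,y)|\lesssim n^{-(d+1)/2}$ for all lattice points $x,y$. This suffices, since $H_n$ will be seen to have Lipschitz constant $O(n^{-(d+1)/2})$.

Let $\rho_m(z)=1+\min(\delta(z),\sqrt m)$. The cone lies in a half-space whose boundary is within distance $\delta(z)$ of $z$. The one-dimensional gambler's ruin estimate, applied to the last $m/2$ steps, gives
\begin{equation}\label{eq:lin}
Q_m(x,z)\leq Cm^{-(d+1)/2}\rho_m(z),\qquad H_m(x,z)\leq Cm^{-(d+1)/2}\delta(z).
\end{equation}
The second bound and interior estimates for the heat equation give the Lipschitz bound. For $\delta(z)\geq1$ they also show that $\nabla_z^3H_t$ and $\partial_t^2H_t$ are $O(t^{-(d+1)/2}\rho_t(z)^{-2})$. Consider
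\[
D_t(z)=\sum_{z'}q(z,z';1)H_t(z',y)-H_{t+1}(z,y).
\]
By Taylor's formula if $\delta(z)$ is large, and by \eqref{eq:lin} otherwise,
\begin{equation}\label{eq:defect}
|D_t(z)|\leq Ct^{-(d+1)/2}\rho_t(z)^{-2}.
\end{equation}
Only points $z$ within bounded distance of $K$ matter below. The sets $\{\delta\geq j\}$ are convex, so a ball of radius $R\geq1$ contains $O(R^{d-1})$ such points with $j\leq\delta(z)<j+1$. Hence, for $1\leq t\leq n$,
\begin{equation}\label{eq:count}
\sum_z\rho_t(z)^{-1}\lesssim t^{(d-1)/2},\quad\text{the sum being over any ball of radius }\sqrt t\log n.
\end{equation}

If $\delta(y)\leq\log^2n$, we are done by \eqref{eq:lin}. Otherwise let $\ell=\lfloor\min(\delta(y)^2/\log^2n,n/2)\rfloor$. Killing is negligible for paths of length $\ell$ which end at $y$. So by the free local limit theorem, $\sum_z|Q_\ell(z,y)-H_\ell(z,y)|\lesssim\ell^{-1/2}$, and only points with $|z-y|\leq\sqrt\ell\log n$ matter. At those points $q(x,z;n-\ell)\lesssim n^{-(d+1)/2}\sqrt\ell$ by \eqref{eq:lin}. Up to an acceptable error we may thus replace $Q_n(x,y)$ by
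\[
\sum_zq(x,z;n-\ell)H_\ell(z,y)=H_n(x,y)+\sum_{t=\ell}^{n-1}\sum_zq(x,z;n-1-t)D_t(z).
\]
Put $m=n-1-t$. If $t\leq n/2$, only points with $|z-y|\leq\sqrt t\log n$ matter, and there $\rho_m(z)\lesssim\rho_t(z)$. By \eqref{eq:lin}--\eqref{eq:count}, the inner sum is $\lesssim n^{-(d+1)/2}/t$. If $t>n/2$, only points with $|z-x|\leq\sqrt m\log n$ matter, and $\rho_t\geq\rho_m$. The inner sum is then $\lesssim n^{-(d+1)/2}/(m+1)$. Summing over $t$ finishes the proof.
\end{proof}

\section{Discrete Polyharmonic Functions and the Expansion}\label{sec:exp}

From now on we fix $\gamma<1$ satisfying \eqref{eq:llt}. After decreasing it, we may assume that no $\lambda_a$ and no nonzero difference $\lambda_a-\lambda_b$ is an integer multiple of $\gamma$. By \eqref{eq:cells} and H\"older continuity, we may also assume that
\begin{equation}\label{eq:holder}
\mu(x)/\pi(x)=1+O(\br x^{-\gamma}),\qquad u_a(\xi)=u_a(x)+O(\br x^{\lambda_a-\gamma})\quad\text{for }\xi\in C_x.
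\end{equation}
For a lattice walk in a convex cone the $m_j$ are Lipschitz, so $\gamma$ can still be taken arbitrarily close to $1$.

For a function $w$ on $\R^d$, let $\|w\|_n=\sup_\xi n^{d/2}e^{|\xi|/\sqrt n}|w(\xi)|$. By \eqref{eq:llt}, for $n$ large and $n\leq m\leq16n$,
\begin{equation}\label{eq:op}
\|wH_m\|_{2n}\leq C\|w\|_n,\qquad\|w(Q_m-H_m)\|_{2n}\leq Cn^{-\gamma/2}\|w\|_n.
\end{equation}
A \textbf{solution} is a sequence of functions $w(n)$, defined for large $n$, with $w(n+1)=w(n)Q_1$ and $\|w(n)\|_n<\infty$. For any sequence of functions, we write $w=O_*(n^{-\sigma/2})$ if $\|w(m)\|_n\leq Cn^{-\sigma/2}$ for all large $n$ and $n\leq m\leq2n$. For example, $E_a=O_*(n^{-\lambda_a/2})$. By \eqref{eq:op}, for a solution it is enough to check this bound at the times $m=n=4^r$.

At these times we rescale, putting $w_r(\xi)=2^{rd}w(2^r\xi,4^r)$. Then $\|w_r\|_1=\|w(4^r)\|_{4^r}$. On the Banach space of measurable functions with norm $\|\cdot\|_1$, a solution satisfies
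\[
w_{r+1}=T_rw_r,\qquad\|T_r-T\|\leq C2^{-\gamma r},
\]
where $T_r$ is the rescaled action of $Q_{3\cdot4^r}$, and $Tw(\xi)=2^d(wH_3)(2\xi)$ is that of $H_{3\cdot4^r}$. With $e_a=E_a(\cdot,1)$ and $\ell_a(w)=\int w\,h_a(\cdot,1)$, we have
\[
Te_a=2^{-\lambda_a}e_a,\qquad\ell_a\circ T=2^{-\lambda_a}\ell_a,\qquad\ell_a(e_b)=\delta_{ab}.
\]

\begin{lemma}\label{lem:spec}
Suppose that $\sigma\in\R$ is not an exponent, and let $\Pi w=\sum_{\lambda_a<\sigma}\ell_a(w)e_a$. Then $T(1-\Pi)$ has spectral radius less than $2^{-\sigma}$. If $\|y_r\|_1\leq2^{-\sigma(r-r_0)}$ for $r\geq r_0$, then
\begin{equation}\label{eq:green}
z_r=\sum_{r_0\leq s<r}T^{r-1-s}(1-\Pi)y_s-\sum_{s\geq r}T^{r-1-s}\Pi y_s
\end{equation}
satisfies $z_{r+1}=Tz_r+y_r$ and $\|z_r\|_1\leq C2^{-\sigma(r-r_0)}$, with $C$ independent of $r_0$.
\end{lemma}

\begin{proof}
The operator $T$ maps the unit ball to an equicontinuous family of functions bounded by $Ce^{-2|\xi|}$, so it is compact. It therefore suffices to exclude an eigenfunction $w$ of $T(1-\Pi)$ with eigenvalue of modulus at least $2^{-\sigma}$.

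Such a $w$ is continuous, vanishes outside $K$ and satisfies $\Pi w=0$. For $\lambda_a>\sigma$ we have $\ell_a(w)=0$ as well, since the eigenvalue differs from $2^{-\lambda_a}$. So $w$ is orthogonal to all $|\xi|^{2k}u_j$. For each $j$, the function $R\mapsto R^{p_j+d-1}\int w(R\theta)m_j(\theta)\,d\theta$ thus decays exponentially and has vanishing even moments. Its cosine transform is analytic and vanishes to infinite order at $0$, so the function is zero. Hence $w=0$.

In \eqref{eq:green}, negative powers of $T$ are taken on the range of $\Pi$, where the eigenvalues exceed $2^{-\sigma}$. Both sums are therefore bounded by geometric series.
\end{proof}

\begin{lemma}\label{lem:U}
For every index $a$ there is a solution $U_a$ such that
\begin{equation}\label{eq:U}
U_a-E_a=O_*\big(n^{-(\lambda_a+\gamma)/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
We look for $w_r=2^{-\lambda_ar}e_a+z_r$ for $r\geq r_0$. The equation for $z$ is
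\[
z_{r+1}=Tz_r+y_r,\qquad y_r=(T_r-T)(2^{-\lambda_ar}e_a+z_r).
\]
With $\sigma=\lambda_a+\gamma$, formula \eqref{eq:green} turns it into a fixed point problem for an affine map on the sequences with $\sup_r2^{\sigma r}\|z_r\|_1<\infty$. The linear part has norm $O(2^{-\gamma r_0})$, so for $r_0$ large there is a fixed point. This gives \eqref{eq:U} at the times $4^r$, and \eqref{eq:op} extends it to all times.
\end{proof}

The next lemma says that these solutions exhaust the asymptotic behaviour of all others.

\begin{lemma}\label{lem:expand}
Fix $N>0$ and solutions $U_a$ satisfying \eqref{eq:U}. Let $m$ be a sufficiently large power of $4$, and let $w$ be a solution defined from time $m$ on, with $\|w(m)\|_m\leq1$. Then there are unique numbers $b_a$, for $\lambda_a<N$, such that
\begin{equation}\label{eq:expand}
\Big\|w(n)-\sum_{\lambda_a<N}b_aU_a(n)\Big\|_n\leq C(m/n)^{N/2}\qquad(n\geq2m).
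\end{equation}
They satisfy $b_a=\int w(m)h_a(\cdot,m)+O(m^{(\lambda_a-\gamma)/2})$. The constants do not depend on $m$ or $w$.
\end{lemma}

\begin{proof}
Uniqueness follows from \eqref{eq:U} and the linear independence of the $e_a$. Let $m=4^{r_0}$. We show by induction on $\sigma\in\gamma\Z$ that there are numbers
\begin{equation}\label{eq:beta}
\beta_a=\ell_a(w_{r_0})+O(2^{-\gamma r_0})\qquad(\lambda_a<\sigma)
\end{equation}
for which $w'=w-\sum_{\lambda_a<\sigma}\beta_a2^{\lambda_ar_0}U_a$ satisfies $\|w'_r\|_1\leq C2^{-\sigma(r-r_0)}$ for $r\geq r_0$. This holds for $\sigma$ very negative, because the $T_r$ are uniformly bounded.

Assume the claim for $\sigma$. Then
\[
\|w'_{r+1}-Tw'_r\|_1\leq C2^{-\gamma r_0}2^{-(\sigma+\gamma)(r-r_0)}.
\]
Let $z$ be the sequence \eqref{eq:green} associated with this right-hand side, at level $\sigma+\gamma$. By Lemma~\ref{lem:spec},
\[
w'_r=z_r+T^{r-r_0}(w'_{r_0}-z_{r_0})=\sum_{\lambda_a<\sigma+\gamma}\beta'_a2^{-\lambda_a(r-r_0)}e_a+O\big(2^{-(\sigma+\gamma)(r-r_0)}\big),
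\]
where $\beta_a'=\ell_a(w'_{r_0})+O(2^{-\gamma r_0})$. The decay of $w'$ forces $\beta'_a=0$ for $\lambda_a<\sigma$. For the remaining indices put $\beta_a=\beta'_a$. They satisfy \eqref{eq:beta}, because by \eqref{eq:U} each term subtracted earlier changes $\ell_a(w_{r_0})$ by only $O(2^{-\gamma r_0})$. The rescaled version of $2^{\lambda_ar_0}U_a$ is $2^{-\lambda_a(r-r_0)}(e_a+O(2^{-\gamma r}))$. Since $\lambda_a>\sigma$, subtracting the new terms gives the claim for $\sigma+\gamma$.

Now take $\sigma\geq N$ and $b_a=\beta_am^{\lambda_a/2}$. The terms with $\lambda_a\geq N$ can be moved into the error, and \eqref{eq:op} gives \eqref{eq:expand} for all $n\geq2m$.
\end{proof}

If $w$ is a solution, then so is $\nabla w(n)=w(n+1)-w(n)$. A priori, this difference is only slightly smaller than $w$. In fact it behaves like a derivative.

\begin{lemma}\label{lem:diff}
If $U_a$ satisfies \eqref{eq:U} for $a=(j,k)$, then $\nabla U_a$ satisfies \eqref{eq:U} for $a'=(j,k+1)$.
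\end{lemma}

\begin{proof}
Let $w=\nabla U_a-U_{a'}$. Since $E_{a'}=\partial_tE_a$, estimate \eqref{eq:U} for $a$ and $a'$ gives
\begin{equation}\label{eq:tele}
\Big\|\sum_{m=n}^{2n-1}w(m)\Big\|_n=\Big\|U_a(2n)-U_a(n)-\sum_{m=n}^{2n-1}U_{a'}(m)\Big\|_n\leq Cn^{-(\lambda_a+\gamma)/2}.
\end{equation}
Expand $w$ by Lemma~\ref{lem:expand} with $N=\lambda_a+2+\gamma$. Suppose that some coefficient $b_e$ is nonzero, and choose the index $e$ with $\lambda_e$ minimal. By \eqref{eq:orth}, $\int E_{e'}(\cdot,t)u_e=\delta_{ee'}$ whenever $\lambda_{e'}=\lambda_e$. Hence $\int w(m)u_e\to b_e$ as $m\to\infty$.

Integrating the sum in \eqref{eq:tele} against $u_e$ therefore gives $nb_e+o(n)$. But by \eqref{eq:tele} this integral is $O(n^{(\lambda_e-\lambda_a-\gamma)/2})=o(n)$, a contradiction. So all coefficients vanish, and $w=O_*(n^{-N/2})$.
\end{proof}

We can now prove the expansion announced in the introduction.

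\begin{theorem}\label{thm:main}
Consider a walk killed outside an admissible cone. There are $\gamma>0$, functions $v_{j,k},v^*_{j,k}$ on $\X$, and sequences $f_{ij}(n)$ defined for large $n$, with the following properties.
\begin{enumerate}
\item We have $\triangle v_{j,0}=0$, $\triangle v_{j,k+1}=v_{j,k}$ and
\[
v_{j,k}(x)=u_{j,k}(x)+O\big(\br x^{p_j+2k-\gamma}\big).
\]
The functions $v^*_{j,k}$ satisfy the same equations for $\triangle^*$, and $v^*_{j,k}/\pi$ satisfies the same estimate.
\item For every $s\geq0$,
\[
\nabla^sf_{ij}(n)=\delta_{ij}\,c_j\,\frac{d^s}{dn^s}n^{-p_j-d/2}+O\big(n^{-s-(p_i+p_j+d+\gamma)/2}\big).
\]
\item For every $N$ there is $C_N$ such that, with $R=\br x+\br y$ and for all $n\geq C_NR^2$,
\[
\Big|q(x,y;n)-\sum_{p_i+p_j+2k+2l<N}v_{i,k}(x)\,v^*_{j,l}(y)\,\nabla^{k+l}f_{ij}(n)\Big|\leq C_N\,n^{-d/2}\Big(\frac R{\sqrt n}\Big)^N.
\]
\end{enumerate}
For a lattice walk in a convex cone, $\gamma$ can be taken arbitrarily close to $1$.
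\end{theorem}

\begin{proof}
Choose $U_j=U_{j,0}$ by Lemma~\ref{lem:U}. By Lemma~\ref{lem:diff} we may take $U_{j,k}=\nabla^kU_j$.

For a state $x$ and $\xi\in C_x$, the sequence $w(n)=Q_n(\xi,\cdot)$ is a solution. Let $m\geq|\xi|^2$ be a power of $4$ which is large enough for Lemma~\ref{lem:expand} and satisfies $m\leq C_N\br x^2$. By \eqref{eq:llt}, $\|w(m)-H_m(\xi,\cdot)\|_m\leq Cm^{-\gamma/2}$, and in particular $\|w(m)\|_m\leq C$. Call $v_{j,k}(x)$ the coefficients given by Lemma~\ref{lem:expand}. By uniqueness they do not depend on $N$ or $m$, and for $n\geq C_N\br x^2$,
\begin{equation}\label{eq:onesided}
\Big\|Q_n(\xi,\cdot)-\sum_{p_j+2k<N}v_{j,k}(x)\nabla^kU_j(n)\Big\|_n\leq C_N\Big(\frac{\br x}{\sqrt n}\Big)^N.
\end{equation}
Since $H_mh_a(\cdot,m)=u_a$, the formula for the coefficients and \eqref{eq:holder} give the estimate for $v_a$ in part 1.

Splitting off the first step of a path shows that applying $\nabla$ to $Q_n(\xi,\cdot)$ is the same as applying $\triangle$ in the variable $x$. The first operation replaces $\nabla^kU_j$ by $\nabla^{k+1}U_j$ in \eqref{eq:onesided}, and the second one replaces $v_{j,k}$ by $\triangle v_{j,k}$. Uniqueness of the coefficients gives $\triangle v_{j,0}=0$ and $\triangle v_{j,k+1}=v_{j,k}$.

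The transposed kernels $Q_n(\xi',\xi)$ also form a semigroup and satisfy \eqref{eq:llt}. All of the above thus applies to them, and yields solutions $U^*_j$ and coefficients $\tilde v_{j,k}(y)$. The functions $v^*_{j,k}=\mu\tilde v_{j,k}$ have the properties stated in part 1.

Define
\[
f_{ij}(n+n')=\int U_i(n)\,U^*_j(n').
\]
This makes sense, as replacing either $n$ by $n+1$ or $n'$ by $n'+1$ inserts the same factor $Q_1$. It follows that
\[
\nabla^{k+l}f_{ij}(n+n')=\int\nabla^kU_i(n)\,\nabla^lU_j^*(n').
\]
Take $|n-n'|\leq1$, so that $|\int ww'|\leq Cn^{-d/2}\|w\|_n\|w'\|_{n'}$. Part 2 now follows from \eqref{eq:U} and the second identity in \eqref{eq:orth}, differentiated $s$ times in $t$.

For part 3, write $q(x,y;n+n')=\mu(y)\int Q_n(\xi,\zeta)Q_{n'}(\zeta,\xi')\,d\zeta$ with $\xi'\in C_y$, and insert \eqref{eq:onesided} and its transpose. The term with indices $a,b$ is $O(n^{-d/2}(R/\sqrt n)^{\lambda_a+\lambda_b})$. So the terms with $\lambda_a+\lambda_b\geq N$, as well as those involving a remainder, are absorbed by the error.
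\end{proof}

We write $V=v_{1,0}$, $V^*=v^*_{1,0}$, and $\tau_x$ for the killing time.

\begin{corollary}\label{cor:dw}
Let $\varepsilon=\min(\gamma/2,p_2-p_1)$. For fixed $x,y$,
\[
q(x,y;n)=n^{-p-d/2}\big(c_1V(x)V^*(y)+O(n^{-\varepsilon})\big).
\]
Furthermore, $\mathbb P(\tau_x>n)\sim\sum_{j,k}v_{j,k}(x)\nabla^k\phi_j(n)$ to all orders, where the sequences $\phi_j$ do not depend on $x$ and $\phi_1(n)\sim n^{-p/2}\int e_{1,0}$.

The functions $V,V^*$ are nonnegative. We have $V(x)>0$ if the killed walk can move from $x$ to states arbitrarily far out in a fixed closed subcone of $K\cup\{0\}$, and $V^*(y)>0$ if it can reach $y$ from such states.
\end{corollary}

\begin{proof}
The first formula is the leading term of Thm.~\ref{thm:main}. The second one is \eqref{eq:onesided} integrated over $\R^d$, with $\phi_j(n)=\int U_j(n)$. By part 1 of the theorem, $V$ and $V^*$ are positive far out in any such subcone. The first formula then shows that they are nonnegative everywhere. Lastly, $V(x)\geq q(x,x';m)V(x')$ and $V^*(y)\geq V^*(y')q(y',y;m)$.
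\end{proof}

The functions occurring in the expansion have an intrinsic description, which answers the question in \cite{N1} about the combinatorially relevant polyharmonic functions.

\begin{corollary}\label{cor:basis}
The $v_{j,k}$ form a basis of the space of polyharmonic functions of polynomial growth.
\end{corollary}

\begin{proof}
They are linearly independent by their asymptotics. Suppose that $\triangle^Mv=0$ and $|v(x)|\leq C\br x^M$. Let $v_n=\sum_{k<M}\binom{-n}{k}\triangle^kv$. Then $|v_n(y)|\leq Cn^M\br y^M$ and $v(x)=\sum_yq(x,y;n)v_n(y)$. Insert \eqref{eq:onesided} with $N>3M$ and let $n\to\infty$. We see that $v$ is a pointwise limit of linear combinations of the finitely many $v_a$ with $\lambda_a<N$, so it lies in their span.
\end{proof}

\subsection{Example: the biharmonic term in a convex cone}

Consider a lattice walk in a convex cone with $p_2>p_1+1$. This includes every planar wedge of opening $\theta<\pi$, where $p_j=j\pi/\theta$. Take $\gamma$ so close to $1$ that $p_2-p_1+\gamma>2$. Then all $f_{ij}$ other than $f=f_{11}$ are $O(n^{-1-\varepsilon}f(n))$ for some $\varepsilon>0$. With the biharmonic functions $W=v_{1,1}$ and $W^*=v^*_{1,1}$, Thm.~\ref{thm:main} gives
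\[
q(x,y;n)=f(n)\left(V(x)V^*(y)-\frac{p+d/2}{n}\big(W(x)V^*(y)+V(x)W^*(y)\big)+O(n^{-1-\varepsilon})\right).
\]
So the pattern seen in \eqref{eq:sw}, where $V=ij$, $W=ij(i^2+j^2)/3$ and $p+d/2=3$, persists in all these cones once a single scalar sequence is factored out. In a wedge, Cor.~\ref{cor:dw} also gives \eqref{eq:dw} with relative error $O(n^{-1/2+\varepsilon})$ for every $\varepsilon>0$.

\subsection{Example: Young tableaux without isolated entries}\label{sec:tableaux}

Let $Y(n)$ be the number of words with $n$ copies of each of the letters $1,2,3$, such that every prefix satisfies $\#1\geq\#2\geq\#3$ and every maximal run of equal letters has length at least $2$. These words encode standard Young tableaux with restricted runs. Kauers and Zeilberger \cite{KZ} conjectured that $Y(n)\sim C\,8^n/n^4$.

Represent the letters by three planar unit vectors at angles of $120^\circ$. As internal state take the current letter, together with the information whether its run has length $1$ or more. A run of length $1$ is continued with probability $1$. A longer run is continued with probability $\frac12$, and replaced by each of the other two letters with probability $\frac14$. Let $o$ be the state at the origin whose current run is a long run of $3$'s. Every path of $3n$ letters from $o$ to $o$ has probability $2^{-3n}$.

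Grouping the letters in threes gives a walk of type (b). It is irreducible and aperiodic, because all sufficiently large letter counts can be realized between any two internal states. By symmetry it has zero drift and scalar covariance. The prefix condition kills it outside a wedge of opening $\pi/3$, so $p=3$ and $Y(n)=8^nq(o,o;n)$. The words $1^{4m}2^{4m}3^{4m}$ pass through points arbitrarily far out on the bisector, whence $V(o)V^*(o)>0$. Cor.~\ref{cor:dw} gives
\[
Y(n)=C\,8^nn^{-4}\big(1+O(n^{-\varepsilon})\big)\qquad\text{for some }C,\varepsilon>0.
\]

\section{Expansions in Powers of $n$}\label{sec:powers}

It is natural to try to expand the sequences $f_{ij}$ further, in order to arrive at \eqref{eq:cfr}. We will now see that this is almost never possible. In this section the walk is fixed, the killing is the standard one, and the cone varies. We write $q_K$ and $p(K)$ accordingly.

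\begin{definition}\label{def:depth}
A cone $K$ has an \textbf{expansion of depth $\alpha>0$} if for some $x,y$,
\begin{equation}\label{eq:depth}
q_K(x,y;n)=An^{-p(K)-d/2}\Big(1+\sum_{s=1}^SA_sn^{-\alpha_s}(\log n)^{k_s}+O(n^{-\alpha})\Big),
\end{equation}
where $A>0$, the $k_s$ are nonnegative integers, and $A_s,\alpha_s$ are complex numbers with $\operatorname{Re}\alpha_s>0$. It has a \textbf{complete expansion} if it has one of every depth.
\end{definition}

By Cor.~\ref{cor:dw}, the leading factor in \eqref{eq:depth} is forced whenever $V(x)V^*(y)>0$. So the definition covers \eqref{eq:cfr}, with or without logarithms. All parameters may depend arbitrarily on the cone.

Fix $\alpha$. For states $x,y$ and an integer $M$, let $\mathcal K(x,y,M)$ be the class of cones satisfying \eqref{eq:depth} in such a way that
\[
p(K),\ S,\ k_s,\ |A_s|,\ A,\ 1/A,\ 1/\operatorname{Re}\alpha_s\ \leq M,
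\]
and the error term is at most $Mn^{-\alpha}$ for $n\geq M$. There are countably many such classes, and every cone with an expansion of depth $\alpha$ belongs to one of them.

\begin{lemma}\label{lem:rigid}
For each class there is a constant $C$ with the following property. If $n\geq C$ and two cones $K,K'$ of the class contain the same states of $B(0,\sqrt n\log n)$, then $|p(K)-p(K')|\leq Cn^{-\alpha}$.
\end{lemma}

\begin{proof}
All constants below depend only on the walk, on $\alpha$ and on the class. Take logarithms in \eqref{eq:depth}, and expand $\log(1+z)$ to an order larger than $2M\alpha$. Doing so for both cones, we obtain for $m\geq C$
\begin{equation}\label{eq:log}
\log\frac{q_K(x,y;m)}{q_{K'}(x,y;m)}=\big(p(K')-p(K)\big)\log m+B_0+\sum_{s=1}^{S'}B_sm^{-\beta_s}(\log m)^{l_s}+O(m^{-\alpha}).
\end{equation}
Here $S'$ and the $l_s$ are bounded, and $\operatorname{Re}\beta_s\geq1/M$. Let $\mathsf DF(m)=F(2m)$, and consider
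\[
\mathsf L=(\mathsf D-1)\prod_{s=1}^{S'}\big(\mathsf D-2^{-\beta_s}\big)^{l_s+1}.
\]
This polynomial in $\mathsf D$ has bounded degree $J$ and bounded coefficients. It annihilates $B_0$ and the sum in \eqref{eq:log}. It sends $\log m$ to the constant $\log2\cdot\prod_s(1-2^{-\beta_s})^{l_s+1}$, whose modulus is bounded below.

By (i), a path from $x$ of length at most $2^Jn$ leaves $B(0,\sqrt n\log n)$ with negligible probability. All other paths are killed by $K$ and $K'$ in the same way. As both $q_K$ and $q_{K'}$ are bounded below by a fixed power of $n$, the left-hand side of \eqref{eq:log} is negligible for $m=n,2n,\dots,2^Jn$. Applying $\mathsf L$ and evaluating at $m=n$ proves the claim.
\end{proof}

\begin{theorem}\label{thm:fail}
Let $\mathcal F$ be a family of admissible cones. Suppose that, for all large $R$, its members cut out at most $CR^D$ different subsets of the states in $B(0,R)$. Then
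\[
\dim_H\big\{p(K):K\in\mathcal F\text{ has an expansion of depth }\alpha\big\}\leq\frac D{2\alpha}.
\]
In particular, the exponents of the cones in $\mathcal F$ with a complete expansion form a set of Hausdorff dimension zero.
\end{theorem}

\begin{proof}
Fix a class $\mathcal K(x,y,M)$. By Lemma~\ref{lem:rigid}, for every large $n$ the exponents of the cones of $\mathcal F$ in this class are covered by $C(\sqrt n\log n)^D$ intervals of length $Cn^{-\alpha}$. They thus form a set of dimension at most $D/2\alpha$. It remains to take the union over the countably many classes.
\end{proof}

\begin{corollary}\label{cor:fail}
Consider the planar wedges with one fixed side, or the circular cones in $\R^d$ with a fixed axis, parametrized by their opening $\theta$.
\begin{enumerate}
\item The openings with a complete expansion form a set of Hausdorff dimension zero.
\item For Lebesgue almost every opening, there is no expansion of any depth $\alpha>d/2$.
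\item For a planar lattice walk, the openings $\theta\in(0,\pi)$ of wedges with an expansion of some depth $\alpha>\frac12$ form a meagre set.
\end{enumerate}
\end{corollary}

\begin{proof}
These families are nested, and $B(0,R)$ contains $O(R^d)$ states. So Thm.~\ref{thm:fail} applies with $D=d$. The map $\theta\mapsto p$ is a diffeomorphism onto its image: for wedges $p=\pi/\theta$, and for circular cones its derivative is nonzero by Hadamard's variational formula. This gives the first two statements.

For the third one, it suffices to fix a rational $\alpha>\frac12$ and to show that the openings in a class $\mathcal K(x,y,M)$ are nowhere dense. Suppose that they are dense in an open interval. Choose $\theta_0$ in this interval such that the moving side passes through a nonzero lattice point. All lattice points off the line containing this side are at distance at least $c$ from it. Hence, with $R=\sqrt n\log n$, the wedges with $\theta_0<\theta<\theta_0+c/R$ contain the same lattice points of $B(0,R)$. By density, two of them belong to the class and have exponents differing by at least $c'/R$. For $n$ large this contradicts Lemma~\ref{lem:rigid}.
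\end{proof}

\textbf{Remarks:}
\begin{itemize}
\item The third statement shows that the relative error $O(n^{-1/2+\varepsilon})$, obtained above for all convex wedges, cannot be improved to $O(n^{-1/2-\varepsilon})$. The bound $1$ on $\gamma$ in Lemma~\ref{lem:convex} and Thm.~\ref{thm:main} is optimal in this sense.
\item Half-spaces cut out only polynomially many subsets of a finite set of points. So Thm.~\ref{thm:fail} also applies to the family of all polyhedral cones with a given number of facets.
\item Thm.~\ref{thm:fail} does not decide the question for any individual cone. In particular, it says nothing against \eqref{eq:cfr} in the quarter plane.
\end{itemize}

\section{Outlook/Open Questions}\label{sec:outlook}

\begin{itemize}
\item The proof of Thm.~\ref{thm:fail} produces no explicit counterexample. Does a complete expansion fail whenever a side of the wedge has irrational slope? For quadratic irrational slopes one may suspect log-periodic terms, which Definition~\ref{def:depth} allows in part.
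\item For almost every wedge, we have an expansion of every depth below $\frac12$ and none of depth above $1$. I expect that $1$ is the true threshold.
\item We have determined the sequences $f_{ij}$ to leading order only. On a percolation cluster their corrections are random, and it would be interesting to know their fluctuations.
\item Section~\ref{sec:exp} uses little besides the estimate \eqref{eq:llt}. An analogue of this estimate for unbounded steps with enough moments should give the expansion up to a corresponding finite order.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{AD} S.~Armstrong and P.~Dario. Elliptic regularity and quantitative homogenization on percolation clusters. \emph{Comm. Pure Appl. Math.} 71 (2018).
\bibitem{BS} R.~Ba\~nuelos and R.~G.~Smits. Brownian motion in cones. \emph{Probab. Theory Related Fields} 108 (1997).
\bibitem{BGO} P.~Bella, A.~Giunti and F.~Otto. Effective multipoles in random media. \emph{Comm. Partial Differential Equations} 45 (2020).
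\bibitem{BL} Z.~Benzaid and D.~A.~Lutz. Asymptotic representation of solutions of perturbed systems of linear difference equations. \emph{Stud. Appl. Math.} 77 (1987).
\bibitem{Ca} T.~K.~Carne. A transmutation formula for Markov chains. \emph{Bull. Sci. Math.} 109 (1985).
\bibitem{CFR} F.~Chapon, \'E.~Fusy and K.~Raschel. Polyharmonic functions and random processes in cones. \emph{Proceedings of AofA 2020}; arXiv:2001.07149.
\bibitem{DG} P.~Dario and C.~Gu. Quantitative homogenization of the parabolic and elliptic Green's functions on percolation clusters. \emph{Ann. Probab.} 49 (2021).
\bibitem{DTW} D.~Denisov, A.~Tarasov and V.~Wachtel. Expansions for random walks conditioned to stay positive. arXiv:2401.09929.
\bibitem{DW} D.~Denisov and V.~Wachtel. Random walks in cones. \emph{Ann. Probab.} 43 (2015), 992--1044.
\bibitem{DZ} D.~Denisov and K.~Zhang. Markov chains in the domain of attraction of Brownian motion in cones. Preprint, 2023.
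\bibitem{DF} D.~Dolgopyat and K.~Fernando. An error term in the central limit theorem for sums of discrete random variables. \emph{Int. Math. Res. Not.} (2023).
\bibitem{EPNR} A.~Elvey Price, A.~Nessmann and K.~Raschel. Logarithmic terms in discrete heat kernel expansions in the quadrant. arXiv:2309.15209.
\bibitem{GW} Th.~Gallay and C.~E.~Wayne. Invariant manifolds and the long-time asymptotics of the Navier--Stokes and vorticity equations on $\R^2$. \emph{Arch. Ration. Mech. Anal.} 163 (2002).
\bibitem{Gr} G.~Grimmett. \emph{Percolation}, second edition. Springer, 1999.
\bibitem{KZ} M.~Kauers and D.~Zeilberger. Counting standard Young tableaux with restricted runs. Preprint, 2020.
\bibitem{KS} A.~Kr\'amli and D.~Sz\'asz. Random walks with internal degrees of freedom. I. Local limit theorems. \emph{Z. Wahrsch. Verw. Gebiete} 63 (1983).
\bibitem{LL} G.~F.~Lawler and V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
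\bibitem{N1} A.~Nessmann. Polyharmonic functions in the quarter plane. arXiv:2212.07258.
\bibitem{N2} A.~Nessmann. Full asymptotic expansion for orbit-summable quadrant walks and discrete polyharmonic functions. arXiv:2307.11539.
\bibitem{Tar} A.~Tarasov. Asymptotic expansions for random walks conditioned to stay positive with arbitrary endpoints. arXiv:2610.33612.
\bibitem{Var} N.~Th.~Varopoulos. Potential theory in conical domains. \emph{Math. Proc. Cambridge Philos. Soc.} 125 (1999).
\end{thebibliography}

\end{document}
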